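\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}[theorem]
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RM}{\mathrm{RM}}

\begin{document}
\title{The Covering Radius of Reed--Muller Codes of Large Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the covering radius $\rho(r,m)$ of the binary Reed--Muller code of order $r\le m/2$ and length $2^m$. We show that $2^{m-1}-\rho(r,m)=2^{m/2}k^{1/2+o(1)}$ whenever $r\to\infty$, where $k$ is the dimension of the code. When $r$ is proportional to $m$, we determine this difference up to a power of $m$. This closes the exponential gap between the bounds of Cohen and Litsyn.
\end{abstract}

\section{Introduction and statement of results}

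Let $\RM(r,m)$ be the space of functions $\F_2^m\to\F_2$ given by polynomials of degree at most $r$. Its covering radius $\rho(r,m)$ is the least integer $\rho$ such that every Boolean function of $m$ variables can be turned into an element of $\RM(r,m)$ by changing at most $\rho$ values. Since the constants lie in $\RM(r,m)$, we have $\rho(r,m)\le 2^{m-1}$, and the problem is to find the size of the difference. We write $2^{m-1}-\rho(r,m)=2^{m-1}\delta(r,m)$, so that
$$\delta(r,m)=\min_{f:\,\F_2^m\to\{\pm1\}}\ \max_{P\in\RM(r,m)}\ \frac1{2^m}\sum_{x\in\F_2^m}f(x)(-1)^{P(x)}.$$
By Parseval's identity,
\begin{equation}\label{parseval}
\delta(r,m)\ge 2^{-m/2}\qquad(r\ge1).
\end{equation}
For $r=1$, the bent functions of Rothaus \cite{Ro} give equality when $m$ is even, and Schmidt \cite{Sc2} proved asymptotic equality when $m$ is odd.

Denote the dimension and the rate of $\RM(r,m)$ by
$$k=k(r,m)=\sum_{i=0}^r\binom mi,\qquad R=R(r,m)=\frac{k(r,m)}{2^m}.$$
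A random choice of $f$ gives the sphere-covering bound in the form
\begin{equation}\label{sphere}
\delta(r,m)\le\sqrt{2R\log2}.
\end{equation}
For fixed $r$, the right side is asymptotically the correlation attained for a random $f$ (see \cite{Sc1}). The question is whether special functions can be much harder to approximate than random ones.

Cohen and Litsyn \cite{CL} studied this question in 1992 (see also \cite{CHLL}, Chapter 9). Let $h(t)=-t\log_2t-(1-t)\log_2(1-t)$, and suppose that $r/m\to\alpha\in(0,1/2)$. They showed that
\begin{equation}\label{cl}
\theta(\alpha)+o(1)\le\frac1m\log_2\big(2^{m-1}-\rho(r,m)\big)\le\frac{1+h(\alpha)}2+o(1),
\end{equation}
where
$$\theta(\alpha)=\begin{cases}\frac12+\alpha\log_2(1+\sqrt2)&\text{if }\alpha\le(2+\sqrt2)^{-1},\\ h(\alpha)&\text{otherwise.}\end{cases}$$
The two exponents in \eqref{cl} differ for every $\alpha\in(0,1/2)$. For fixed $r\ge2$, Carlet and Mesnager \cite{CM} improved \eqref{parseval} by the factor $\sqrt{15}\,(1+\sqrt2)^{r-2}+o(1)$, while \eqref{sphere} leaves room for a factor of order $m^{r/2}$.

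Our purpose is to show that the sphere-covering bound gives the true exponent. We prove the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all integers $1\le r\le m/2$,
$$\Big(\frac rm\Big)^{C\log 2r}\sqrt{R(r,m)}\ \le\ \delta(r,m)\ \le\ \sqrt{2R(r,m)\log2}.$$
\end{theorem}

\noindent\textbf{Remark 1.} To find a polynomial which correlates with $f$, we average over $\RM(r,m)$ with a weight which is the square of a character sum. Such weights underlie Tiet\"av\"ainen's bound \cite{Ti} in terms of the dual distance. The idea of supporting the sum on the error patterns which the dual code corrects comes from Regev's reduction \cite{Re} and from the decoded quantum interferometry of Jordan et al.\ \cite{Jo}. Lemma \ref{lem-cover} is a version of their argument.

\noindent\textbf{Remark 2.} The main task is then to show that the dual code, whose rate $1-R$ may be exponentially close to $1$, corrects nearly as many random errors as its redundancy allows. Abbe, Shpilka and Wigderson \cite{ASW} studied such codes through a reduction to erasures, which halves the degree. We instead combine estimates of one bit obtained from many subspaces, as Reeves and Pfister \cite{RP} and Abbe and Sandon \cite{AS} did at constant rate. We do this by Finner's inequality, and lose only $\log_2r+O(1)$ in the degree.

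\vspace{1em}
The factor lost in Theorem \ref{main} is a small power of $k$ as soon as $r$ is large. In particular, the upper bound in \eqref{cl} is sharp.

\begin{coro}\label{cor}
Uniformly for $1\le r\le m/2$, we have
$$2^{m-1}-\rho(r,m)=2^{m/2}\,k^{\frac12+O\left(\frac{\log2r}{r}\right)}.$$
If $m\to\infty$ and $r/m\to\alpha\in(0,1/2)$, then
$$\frac1m\log_2\big(2^{m-1}-\rho(r,m)\big)\longrightarrow\frac{1+h(\alpha)}2.$$
\end{coro}

For fixed $r$, Theorem \ref{main} improves \eqref{parseval} by a factor $\gg_r m^{r/2-O(\log 2r)}$. It gives nothing new for small orders such as $r=2$. When $r$ is a little larger than $\log_2m$, we have an explicit bound, whose proof quotes no result on Reed--Muller codes.

\begin{theorem}\label{explicit}
Let $j=\lceil\log_2m\rceil+3$, and suppose that $j\le r<m$. Then
$$\delta(r,m)\ge\frac12\sqrt{\frac{R(r-j,m-j)}{m}}.$$
Consequently, for fixed $\alpha\in(0,1/2)$, $r=\lfloor\alpha m\rfloor$ and large $m$,
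\begin{equation}\label{linear}
m^{-\frac12\log_2(1/\alpha)}\sqrt{R}\ \ll_\alpha\ \delta(r,m)\ \ll\ \sqrt R.
\end{equation}
\end{theorem}

We do not determine the remaining power of $m$ in \eqref{linear}; the Remarks at the end of Section \ref{sec-explicit} explain the limitation of the method. We close this section with two numerical comparisons.

\textbf{Example 1.} Take $r=m/4$. The bounds \eqref{cl} place the exponent of $2^{m-1}-\rho(r,m)$ between $0.8178\ldots$ and $0.9056\ldots$. By Corollary \ref{cor} it is the second number, and \eqref{linear} gives $\sqrt R/m\ll\delta(r,m)\ll\sqrt R$.

\textbf{Example 2.} Consider the least $r$ such that every Boolean function has correlation at least $2^{-m/10}$ with some polynomial of degree at most $r$. By \eqref{cl}, the ratio $r/m$ is asymptotically between $0.243$ and $0.316$, to three decimal places. Corollary \ref{cor} shows that it tends to the smaller value, which is the root of $h(\alpha)=4/5$ in $(0,1/2)$.

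\section{Proof of Theorem \ref{main}}

We use two known results. The first is Finner's extension of H\"older's inequality \cite{Fi}.

\begin{lem}\label{lem-finner}
Let $g_1,\ldots,g_t$ be nonnegative functions of finitely many independent random variables. Suppose that, for each of the variables, at most $K$ of the functions depend on it, where $K\ge1$. Then
$$\E\prod_{i=1}^tg_i^{1/K}\le\prod_{i=1}^t(\E g_i)^{1/K}.$$
\end{lem}

The second is a theorem of Ben-Eliezer, Hod and Lovett \cite{BHL} on the bias
$$b(P)=\frac1{2^m}\sum_{x\in\F_2^m}(-1)^{P(x)}.$$

\begin{lem}\label{lem-bhl}
There are absolute constants $c_1,c_2\in(0,1)$ such that, for $1\le r\le m/2$, the proportion of $P\in\RM(r,m)$ with $|b(P)|>2^{-c_1m/r}$ is at most $2^{-c_2k(r,m)}$.
\end{lem}

We now fix some notation. Let $0\le r<m$, $V=\F_2^m$, $n=2^m$, $0<p\le1/2$ and $q=1-p$. Let $\Sigma$ be the dual vector space of $\RM(r,m)$, and write $\E_P$ for the average over $P\in\RM(r,m)$. For $x\in V$, let $v_x\in\Sigma$ be evaluation at $x$. The \emph{syndrome} of $e\in\F_2^V$ is
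$$S(e)=\sum_{x\in V}e_xv_x\in\Sigma.$$
Give $\F_2^V$ the probability measure $\pi$ under which the coordinates $e_x$ are independent and equal to $1$ with probability $p$. Let $\mu$ be the law of $S(e)$, and let $\mu_x$ be its law conditional on $e_x=0$. The vectors $v_y$ span $\Sigma$, and their sum is zero because $r<m$. Hence those with $y\ne x$ still span $\Sigma$, and $\mu_x$ is positive everywhere.

Define the Bhattacharyya parameter
\begin{equation}\label{defZ}
Z=Z(r,m;p)=\sum_{s\in\Sigma}\sqrt{\mu_x(s)\mu_x(s+v_x)}.
\end{equation}
It does not depend on $x$, since $\RM(r,m)$ is invariant under translations. By Cauchy's inequality, $Z\le1$. From $\mu(s)=q\mu_x(s)+p\mu_x(s+v_x)$ we get
$$\mu(s)\mu(s+v_x)=\mu_x(s)\mu_x(s+v_x)+pq\big(\mu_x(s)-\mu_x(s+v_x)\big)^2,$$
and therefore
\begin{equation}\label{Zmu}
Z\le\sum_{s\in\Sigma}\sqrt{\mu(s)\mu(s+v_x)}\qquad(x\in V).
\end{equation}

We first show that a small value of $Z$ bounds the covering radius.

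\begin{lem}\label{lem-cover}
We have $\delta(r,m)\ge2\sqrt{pq}-3nZ/p$. In particular, if $m\ge2$, $2^{-m}\le p\le1/4$ and $Z\le2^{-4m}$, then $\delta(r,m)\ge\sqrt p$.
\end{lem}

\noindent\textit{Proof.} For $s\in\Sigma$, define $y(s)\in\F_2^V$ by putting $y(s)_x=1$ if and only if $\mu_x(s+v_x)>\mu_x(s)$. Conditional on $e_x=0$ the syndrome has law $\mu_x$, and conditional on $e_x=1$ it has law $\mu_x(\cdot+v_x)$. In both cases, the probability that $y(S(e))_x\ne e_x$ is at most
$$\sum_s\min\big(\mu_x(s),\mu_x(s+v_x)\big)\le Z.$$
Let $\mathcal D=\{e: y(S(e))=e\}$. Then $S$ is injective on $\mathcal D$, and
\begin{equation}\label{block}
\varepsilon:=1-\pi(\mathcal D)\le nZ.
\end{equation}

Fix $f:V\to\{\pm1\}$. Write $f^e=\prod_{x:\,e_x=1}f(x)$, and put
$$F(P)=\frac1n\sum_{x\in V}f(x)(-1)^{P(x)},\qquad W(P)=\sum_{e\in\mathcal D}\sqrt{\pi(e)}\,f^e\,(-1)^{S(e)(P)}.$$
By orthogonality, $\E_PW(P)^2=\pi(\mathcal D)\le1$, and for each $x\in V$,
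\begin{equation}\label{pairs}
f(x)\,\E_P\big[W(P)^2(-1)^{P(x)}\big]=\sum_{\substack{e,e'\in\mathcal D\\ S(e')=S(e)+v_x}}\sqrt{\pi(e)\pi(e')}\,f^ef^{e'}f(x).
\end{equation}
Let $e^*$ denote $e$ with the coordinate at $x$ changed. Then $S(e^*)=S(e)+v_x$ and $\pi(e^*)\le\pi(e)/p$.

In the terms of \eqref{pairs} with $e'=e^*$ we have $f^ef^{e'}f(x)=1$. The sum of $\sqrt{\pi(e)\pi(e^*)}$ over all $e\in\F_2^V$ is $2\sqrt{pq}$. Removing those $e$ for which $e\notin\mathcal D$ or $e^*\notin\mathcal D$, we find that these terms contribute at least $2\sqrt{pq}-2\varepsilon/p$.

In any other term, $e^*$ differs from $e'$ and has the same syndrome, so $e^*\notin\mathcal D$. In the same way $(e')^*\notin\mathcal D$. Moreover, each of $e$ and $e'$ determines the other. By Cauchy's inequality, the total absolute value of these terms is at most
$$\sum_{e:\ e^*\notin\mathcal D}\pi(e)\le\frac{\varepsilon}{p}.$$

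Finally, $\max_PF(P)\ge0$ since $F(P+1)=-F(P)$. Averaging \eqref{pairs} over $x$, we obtain
$$\max_PF(P)\ge\E_P\big[F(P)W(P)^2\big]\ge2\sqrt{pq}-\frac{3\varepsilon}p.$$
With \eqref{block}, this proves the first assertion. Under the hypotheses of the second, the right side is at least $\sqrt{3p}-3\cdot2^{-2m}\ge\sqrt p$.\hfill$\square$

\vspace{1em}
The next lemma allows us to amplify a weak bound for $Z$.

\begin{lem}\label{lem-square}
For $1\le r<m$, we have $Z(r,m;p)\le Z(r-1,m-1;p)^2$. Hence
\begin{equation}\label{iterate}
Z(r,m;p)\le Z(r-j,m-j;p)^{2^j}\qquad(0\le j\le r<m).
\end{equation}
\end{lem}

\noindent\textit{Proof.} Put $Z'=Z(r-1,m-1;p)$, and take $x=0$ in \eqref{defZ}. Let $A=\ker\lambda$ be a linear hyperplane of $V$. Let $\Sigma_A$ and $S_A$ be the syndrome space and the syndrome map for polynomials of degree at most $r-1$ on $A$, and let $w_A\in\Sigma_A$ be evaluation at $0$.

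If $Q$ is such a polynomial, then its extension by zero to $V$ equals $(1+\lambda)\widetilde Q$, where $\widetilde Q$ is any extension of $Q$ of degree at most $r-1$. Thus extension by zero is a linear map into $\RM(r,m)$. Its transpose $T_A:\Sigma\to\Sigma_A$ satisfies
$$T_AS(e)=S_A(e|_A),\qquad T_Av_0=w_A.$$
Let $\nu_A$ be the law of $S_A(e|_A)$ conditional on $e_0=0$, which is positive everywhere, and define
$$g_A(s)=\sqrt{\frac{\nu_A(T_As+w_A)}{\nu_A(T_As)}}\qquad(s\in\Sigma).$$
Then $g_A(s)g_A(s+v_0)=1$. Conditional on $e_0=0$, the random variable $g_A(S(e))$ depends only on the coordinates $e_y$ with $y\in A\setminus\{0\}$, and its mean is
$$\sum_{t\in\Sigma_A}\sqrt{\nu_A(t)\nu_A(t+w_A)}=Z'.$$

Let $K=2^{m-1}-1\ge1$. There are $2K+1$ linear hyperplanes, and each $y\ne0$ lies in exactly $K$ of them. Put $G=\prod_Ag_A^{1/K}$. By Lemma \ref{lem-finner} and $Z'\le1$,
$$\sum_s\mu_0(s)G(s)\le(Z')^{(2K+1)/K}\le(Z')^2.$$
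Since $G(s)G(s+v_0)=1$, Cauchy's inequality gives
$$Z(r,m;p)=\sum_s\sqrt{\mu_0(s)G(s)}\,\sqrt{\mu_0(s+v_0)G(s+v_0)}\le\sum_s\mu_0(s)G(s).$$
This proves the first assertion, and \eqref{iterate} follows by induction.\hfill$\square$

\vspace{1em}
The starting bound comes from Lemma \ref{lem-bhl} and the uncertainty principle, as in \cite{DS}.

\begin{lem}\label{lem-start}
There is an absolute constant $m_0$ with the following property. If $m\ge m_0$, $3\le r\le m/2$ and $p=c_2R(r,m)/(8m)$, then $p\ge2^{-m}$ and
$$Z(r,m;p)\le2^{-c_1m/(2r)}.$$
\end{lem}

\noindent\textit{Proof.} Put $\ell=pn=c_2k/(8m)$. Since $k\ge\binom m3$, we have $\ell\gg m^2$, and so $p\ge2^{-m}$ for large $m$. Let $\mathcal T$ be the set of syndromes of vectors with at most $2\ell$ nonzero coordinates. By counting and by Chernoff's bound,
$$|\mathcal T|\le(n+1)^{2\ell}\le2^{4\ell m}=2^{c_2k/2},\qquad \mu(\Sigma\setminus\mathcal T)\le \exp(-\ell/3).$$
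Let $\psi=\sqrt\mu\cdot1_{\mathcal T}$ and $\widehat\psi(P)=\sum_s\psi(s)(-1)^{s(P)}$. Then
$$\|\sqrt\mu-\psi\|_2\le \exp(-\ell/6),\qquad \E_P\widehat\psi(P)^2\le1,\qquad\max_P\widehat\psi(P)^2\le|\mathcal T|.$$
We average \eqref{Zmu} over $x$, and use orthogonality and Lemma \ref{lem-bhl}. This gives
\begin{align*}
Z&\le\frac1n\sum_{x\in V}\sum_s\psi(s)\psi(s+v_x)+2\exp(-\ell/6)\\
&=\E_P\big[\widehat\psi(P)^2\,b(P)\big]+2\exp(-\ell/6)\\
&\le2^{-c_1m/r}+2^{-c_2k/2}+2\exp(-\ell/6).
\end{align*}
Write $u=2^{-c_1m/(2r)}$. For large $m$, the last line is at most $u^2+2^{-m}$. On the other hand $2^{-m/6}\le u\le2^{-c_1}$, so $u-u^2\ge(1-2^{-c_1})2^{-m/6}\ge2^{-m}$ for large $m$. Hence $Z\le u$.\hfill$\square$

\vspace{1em}
\noindent\textbf{\textit{Proof of Theorem \ref{main}.}}

For the upper bound, choose the values of $f$ independently and uniformly, and let $M=\max_P\sum_xf(x)(-1)^{P(x)}$. For $t>0$, Jensen's inequality gives
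$$\exp(t\,\E M)\le2^k(\cosh t)^n\le2^k\exp(nt^2/2).$$
Taking $t=\sqrt{2R\log2}$, we get $\E M\le n\sqrt{2R\log2}$, which proves \eqref{sphere}.

For the lower bound, let
$$j=\lceil\log_2(16r/c_1)\rceil.$$
Choose an absolute constant $r_0\ge\max(6,m_0)$ such that $j\le r/2$ whenever $r\ge r_0$. If $r<r_0$, then $m/r\ge2$ gives $k\le(3m/r)^r\le(m/r)^{3r_0}$. The result then follows from \eqref{parseval}, since $2^{-m/2}=\sqrt{R/k}$.

Now let $r\ge r_0$, and put
$$r'=r-j,\qquad m'=m-j,\qquad p=\frac{c_2R(r',m')}{8m'}.$$
We have $3\le r'\le m'/2$ and $m'\ge m/2\ge m_0$. Lemma \ref{lem-start} applies to $(r',m')$ and shows that $2^{-m}\le p\le1/4$. Combined with \eqref{iterate}, it gives
$$Z(r,m;p)\le2^{-2^jc_1m'/(2r')}\le2^{-2^jc_1m/(4r)}\le2^{-4m}.$$
Thus, by Lemma \ref{lem-cover},
\begin{equation}\label{almost}
\delta(r,m)^2\ge p\ge\frac{c_2R(r-j,m-j)}{8m}.
\end{equation}

It remains to compare the two rates. We have
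\begin{equation}\label{binom}
\binom{m-j}{r-j}=\binom mr\prod_{i=0}^{j-1}\frac{r-i}{m-i}.
\end{equation}
Each factor in the product is at least $r/(2m)$. Also $k(r,m)\le m\binom mr$, because $r\le m/2$. Hence $R(r-j,m-j)\ge(r/m)^jR(r,m)/m$, and \eqref{almost} yields
$$\delta(r,m)^2\ge\frac{c_2}{8m^2}\Big(\frac rm\Big)^jR(r,m).$$
Since $m/r\ge2$, we have $m\le(m/r)^{1+\log_2r}$ and $8/c_2\le(m/r)^{\log_2(8/c_2)}$. As $j=O(\log2r)$, the theorem follows.\hfill$\square$

\vspace{1em}
\noindent\textbf{\textit{Proof of Corollary \ref{cor}.}}

We have $k\ge\binom mr\ge(m/r)^r$, so that $2\le m/r\le k^{1/r}$. Since $2^{m-1}\sqrt R=\frac12\,2^{m/2}k^{1/2}$, Theorem \ref{main} gives
$$2^{m/2}k^{\frac12-\frac{1+C\log2r}r}\le2^{m-1}-\rho(r,m)\le2^{m/2}k^{\frac12}.$$
This is the first assertion. If $r/m\to\alpha\in(0,1/2)$, then $r\to\infty$ and $\log_2k=(h(\alpha)+o(1))m$, which gives the second.\hfill$\square$

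\section{Proof of Theorem \ref{explicit}}\label{sec-explicit}

We keep the notation of the previous section, and replace Lemma \ref{lem-start} by the estimate
\begin{equation}\label{entropy}
Z(r,m;p)^2\le\frac{h(p)}{R(r,m)}\qquad(0\le r<m).
\end{equation}
It rests on the usual comparison between the Bhattacharyya parameter and conditional entropy (see \cite{Ar}), which we include.

Choose $I\subset V$ such that the $v_x$ with $x\in I$ form a basis of $\Sigma$, and write $S(e)=\sum_{x\in I}X_xv_x$ with $X_x\in\F_2$. Let $H$ denote entropy in bits. Since $S(e)$ is a function of $e$, the chain rule gives
\begin{equation}\label{chain}
nh(p)\ge H(S(e))\ge\sum_{x\in I}H\big(X_x\mid (X_y)_{y\in I\setminus\{x\}}\big).
\end{equation}
Fix $x\in I$. The values of the other coordinates correspond to the unordered pairs $\{s,s+v_x\}$. To each pair attach $w=\mu(s)+\mu(s+v_x)$ and $t=\mu(s)/w$. The conditional entropy in \eqref{chain} is then $\sum wh(t)$, the sum being over pairs, and $\sum w=1$.

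For $|z|\le1$ we have
$$1-h\Big(\frac{1-z}2\Big)=\frac1{\log2}\sum_{i\ge1}\frac{z^{2i}}{2i(2i-1)}\le z^2,$$
that is, $h(t)\ge4t(1-t)$. By Cauchy's inequality and \eqref{Zmu},
$$\sum wh(t)\ge\Big(\sum2w\sqrt{t(1-t)}\Big)^2=\Big(\sum_{s\in\Sigma}\sqrt{\mu(s)\mu(s+v_x)}\Big)^2\ge Z^2.$$
Since $|I|=k$, inserting this in \eqref{chain} proves \eqref{entropy}. Together with \eqref{iterate}, we get
\begin{equation}\label{Zexplicit}
Z(r,m;p)\le\left(\frac{h(p)}{R(r-j,m-j)}\right)^{2^{j-1}}\qquad(0\le j\le r<m).
\end{equation}

Now let $j=\lceil\log_2m\rceil+3\le r$, and put
$$R'=R(r-j,m-j),\qquad p=\frac{R'}{4m}.$$
Since $2^j\ge8m$ and $2^{j-m}\le R'\le1$, we have $2^{1-m}\le p\le1/4$. Hence
$$h(p)\le p\log_2(3/p)\le p(m+1)\le R'/2.$$
By \eqref{Zexplicit}, $Z(r,m;p)\le2^{-2^{j-1}}\le2^{-4m}$. Lemma \ref{lem-cover} gives $\delta(r,m)\ge\sqrt p$, which is the first assertion of the theorem.

Finally, let $r=\lfloor\alpha m\rfloor$ with $\alpha\in(0,1/2)$ fixed and $m$ large. Then $k(r,m)\ll_\alpha\binom mr$, and the product in \eqref{binom} is $\alpha^j(1+O_\alpha(j^2/m))$. Therefore
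$$R'\gg_\alpha(2\alpha)^jR\gg_\alpha m^{1-\log_2(1/\alpha)}R.$$
This gives the lower bound in \eqref{linear}, and the upper bound is \eqref{sphere}.\hfill$\square$

\medskip

\textbf{Remarks.} The kernel of $S$ is the dual code $\RM(m-r-1,m)$. By \eqref{block}, this code can be decoded on the binary symmetric channel with block error probability at most $2^m$ times the right side of \eqref{Zexplicit}. For $r=\lfloor\alpha m\rfloor$ it therefore corrects $km^{-O_\alpha(1)}$ random errors, where $k$ is its redundancy.

This also shows the limit of the method. An error pattern can be recovered from its syndrome with high probability only if $h(p)\le(1+o(1))R$. So when $R$ is small, Lemma \ref{lem-cover} cannot give a lower bound of larger order than $\sqrt{R/\log(1/R)}$. For $r=1$ this loss really occurs, because of bent functions. We do not know whether $\delta(r,m)\gg\sqrt R$ for all $r\ge2$.

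\end{document}
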